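\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{parrafo}[theorem]{{\!}}
\numberwithin{equation}{theorem}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathbb Q}

\title[Simplification of the multiplicity along valuations]{Simplification of the multiplicity along valuations in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a variety of dimension $n$ over an algebraically closed field of characteristic $p$, with highest multiplicity $s\geq 2$. The problem of simplification asks whether the multiplicity can be lowered by blowing up regular centers of multiplicity $s$. We show that this can be done locally, along any zero-dimensional valuation of rank one, whenever $s<p$ and $p$ exceeds a bound depending only on $n$. In particular, such valuations are uniformized by blow ups at regular equimultiple centers.

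This follows from a local resolution theorem for Rees algebras generated in degrees less than $p$. The order of the algebra is arbitrary, so hypersurfaces of maximal contact need not exist, and nothing is assumed about the defect of the valuation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a variety over an algebraically closed field $k$, let $s\geq2$ be its highest multiplicity, and let $F_s(X)$ be the set of points of multiplicity $s$. The blow up at a regular center contained in $F_s(X)$ is called \emph{$F_s$-permissible}, and it does not raise the multiplicity. A \emph{simplification} is a sequence of such blow ups at the end of which $F_s$ is empty. Simplifications exist in characteristic zero \cite{V}. Their existence in characteristic $p>0$ is the question behind the work of Abad, Bravo and Villamayor on finite morphisms \cite{ABV}.

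Here we study the local form of this question. By a \emph{valuation} we will mean one of rank one and with residue field $k$. A \emph{local blow up along $\nu$} consists of passing to an \'etale neighborhood of the center of $\nu$, blowing up a regular subscheme through that point, and taking the new center of $\nu$.

\begin{theorem}\label{thm:mult}
For every $n$ there is a number $p_0(n)$ with the following property. Let $X$ be a variety of dimension $n$ over an algebraically closed field of characteristic $p>p_0(n)$, and let $\nu$ be a valuation centered at a point of multiplicity $s$, with $2\leq s<p$. Then the multiplicity at the center of $\nu$ drops after finitely many $F_s$-permissible local blow ups. Hence $\nu$ is uniformized by local blow ups at regular equimultiple centers.
\end{theorem}

\medskip\noindent{\bf Rees algebras.}
The condition $s<p$ does not reduce the problem to the methods of characteristic zero. It allows one to describe $F_s(X)$ by a Rees algebra on a smooth $n$-dimensional variety, but the order of this algebra is arbitrary. Already for $Z^2=f$ one meets an arbitrary function $f$. So the substance of Theorem~\ref{thm:mult} is the following result.

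\begin{theorem}\label{thm:rees}
Let $V$ be a smooth variety of dimension $n$ over $k$, with $p>p_0(n)$, and let $\G$ be a non-zero Rees algebra on $V$ generated in degrees less than $p$. For every valuation $\nu$ centered on $V$ there is a finite sequence of $\G$-permissible local blow ups after which the center of $\nu$ is not in the singular locus of the transform of $\G$.
\end{theorem}

These results fall short of a full solution of the problem of simplification. They are local, they concern the valuations specified above, and they say nothing when $s\geq p$ or $p\leq p_0(n)$.

\medskip\noindent{\bf Relation with earlier work.}
In positive characteristic, resolution by permissible centers is known for surfaces \cite{CJS}. Cossart and Piltant proved a local version for certain three-dimensional hypersurfaces of degree $p$ \cite{CP}. In arbitrary dimension, elimination leads to the so called monomial case \cite{BV}, and the residual order may grow indefinitely \cite{HP}. Cutkosky and Mourtada \cite{CM} extended Zariski's reduction of the multiplicity \cite{Z}, for the same valuations as ours. They assume a defectless projection and embedded local uniformization in lower dimension, and their transformations need not be permissible.

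Perry and Schreieder have recently sketched a proof of resolution in characteristic large with respect to the dimension, based on Jung's method \cite{PS}. Their note also reports an anonymous Lean proof of resolution in all characteristics, whose precise statement we have not seen. We use neither result, and the existence of a resolution does not by itself provide equimultiple centers.

\medskip\noindent{\bf Ideas of the proof.}
We approach $\nu$ by monomial valuations. The direction of each move is a vector of weights, as in weighted resolution \cite{ATW}, but it is chosen by minimizing a convex \emph{cost} with rapidly decreasing coefficients. The minimal cost does not decrease, because the losses caused by inseparability are of relative size $1/p$. Ordinary blow ups can follow these monomial valuations at a short distance. They are permissible because the weights are at most $1$, and because the distance is covered by an exceptional monomial set aside at the beginning.

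\medskip\noindent{\bf On the organization of the paper.}
In Part~\ref{p1} we state the key result, Proposition~\ref{key}, and prove the inequality on which it rests, Theorem~\ref{dom}. The process of approximation is constructed in Part~\ref{p2}. In Part~\ref{p3} we check that it is permissible, and prove Theorems~\ref{thm:mult} and~\ref{thm:rees}.

\part{Valuations and weights}\label{p1}

\section{Permissible transformations along a valuation}

\begin{parrafo}{\bf General setting and notation.}
The letter $K$ stands for constants depending only on $n$, and $p$ is large with respect to all of them. We set
\[
\lambda_i=10^{-3i},\qquad \zeta=\lambda_n,\qquad \chi=1/(4np),\qquad \eta=1/p^2 .
\]
Let $R$ be the henselization of the local ring of a smooth variety of dimension at most $n$ at a closed point, and let $\nu$ be a valuation dominating $R$. We henselize after each blow up. The valuation extends, by passing to the henselization of its ring.

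A \emph{boundary} is a part of a regular system of parameters, and $\pi$ denotes the product of its elements. Consider a pair $(J,b)$, with $J\neq0$ an ideal and $b$ a positive integer. A center is \emph{permissible} if it is regular, has normal crossings with the boundary, and $J$ has order at least $b$ along it. The transform of $J$ is obtained by dividing by the $b$-th power of the exceptional equation, which is added to the boundary. Monomials in the boundary may have rational exponents. If $J=M^bJ'$, with $M$ the largest possible monomial, then $\ord(J')/b$ is the \emph{residual order}.
\end{parrafo}

The next lemma is a permissible form of the Perron transformations of \cite{Z}.

\begin{lemma}\label{perron}
Suppose that $J\subset(N\pi)^b$, where $N$ is a monomial with exponents $\geq-1$. Assume that these exponents are non-negative, or that $\nu(N)\geq\nu(\pi)$. Fix finitely many Laurent monomials of non-negative value. Then there is a permissible sequence after which the boundary has rationally independent values, $N$ and the given monomials have non-negative exponents, and the transform of $J$ lies in $(N\pi)^b$ for the new $\pi$. The value $\nu(\pi)$ does not increase.
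\end{lemma}

\begin{proof}
We only blow up ideals $\langle z_1,z_2\rangle$ generated by two boundary elements. The pull-back of $\pi$ is then the new $\pi$ times the exceptional equation, so the inclusion is preserved.

If the exponent $n_1$ of $z_1$ in $N$ is negative, then some $n_2$ is at least $1$, and $\langle z_1,z_2\rangle$ is permissible. The new element has exponent $n_1+n_2\geq0$. Either $z_1$ leaves the boundary, or the sum of the positive exponents drops by $|n_1|$. So all exponents become non-negative, and from then on all such centers are permissible. They suffice to principalize any monomial ideal \cite{Go}. Apply this to the ideal generated by the numerator and the denominator of each given monomial, and of any non-trivial monomial of value zero. In the latter case the boundary loses an element.
\end{proof}

\begin{proposition}\label{key}
There is a number $L=L(n,p)$ with the following property. Suppose that $J\subset M^b$ for a monomial $M$ with $\nu(M)\geq L\,\nu(\pi)>0$. Then there is a permissible sequence, during which parameters may be added to the boundary, after which the residual order is at most $1+2\chi$.
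\end{proposition}

Here $b$ and the order of $J$ are arbitrary. The proof will be completed in Section~\ref{s:perm}.

\section{Domination by monomial valuations}

In this section valuations are real valued, with arbitrary residue field.

\begin{parrafo}\label{setting}{\bf Setting.}
Let $\kappa=k[x_1^{\pm1},\dots,x_r^{\pm1}]$, let $A_{m+1}=\kappa[z]$ for a finite set of variables $z$, and let $A_i=A_{i+1}[y_i]$ for $i=m,\dots,1$, with $m\leq n$. These rings carry two gradings. One is by real numbers, and the degrees of the $x_l$ are rationally independent. The other is by positive weights $w$ on the $y_i$ and $z$, with $\kappa$ in weight zero. \emph{Homogeneous} refers to both. \emph{Triangular coordinates} are obtained by replacing each $y_i$ by a homogeneous element $y_i-g_i$, with $g_i\in A_{i+1}$. A vector $\delta$ of weights on such coordinates and on $z$ defines a monomial valuation, trivial on $\kappa$, also denoted by $\delta$. We write $D^{(\gamma)}$ for Hasse derivatives.

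For a power $Q$ of $p$, every $G\in A_i$ is uniquely a sum $\sum G_\beta^Q\,m_\beta$, where the $m_\beta$ are the monomials in all the variables with exponents in $[0,Q)$. These are the components that define Frobenius roots of ideals \cite{BMS}.

Let $u$ be a valuation, non-negative on $A_1$. Suppose that there are numbers $u_1,\dots,u_m,a$ and weights $\delta^0$ on $z$ such that:
\begin{enumerate}
\item[(U1)] On $A_i$, $u$ is a Gauss valuation of radius $u_i$. That is, $u(\sum c_l(y_i-g)^l)=\min(u(c_l)+lu_i)$ for some $g$ in a valued extension of the fraction field of $A_{i+1}$.
\item[(U2)] For $i\leq m+1$, homogeneous $G\in A_i$ and any triangular coordinates,
\[Q\,u(G_\beta)\geq u(G)-(Q-1)(a+u_i+\dots+u_m).\]
\item[(U3)] $\delta^0\geq u$ on the homogeneous elements of $A_{m+1}$.
\end{enumerate}
Set $\Delta=a-\sum u(z)$ and $\mathbf u=(u_1,\dots,u_m,\delta^0)$.

Condition (U2) holds if, on each $A_i$, $u$ is monomial in a regular system of parameters $t$ at some prime, with weights of sum $a+u_i+\dots+u_m$. Indeed, the components of a multiple of $t^{Q\gamma+\gamma'}$ are multiples of $t^\gamma$.
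\end{parrafo}

\begin{parrafo}\label{costs}{\bf Costs.}
Let $C_{m+1}(t;\delta_z)$ be a non-decreasing sublinear function. For $i\leq m$ define
\begin{equation}\label{cost}
C_i(t;\delta_i,\dots)=(0.8\lambda_i+\beta_i)\delta_i+C_{i+1}+\max\{0.2\lambda_i\delta_i,\ C_{i+1}+\lambda_i\varepsilon_it\},
\end{equation}
where $C_{i+1}$ stands for $C_{i+1}(\delta_i;\delta_{i+1},\dots)$, and $|\beta_i|\leq0.01\lambda_i$, $0\leq\varepsilon_i\leq1$, $\varepsilon_1=0$. These functions are non-decreasing and sublinear. The right hand side has slope between $0.79\lambda_i$ and $1.01\lambda_i$ in $\delta_i$, and between $1$ and $2$ in $C_{i+1}$. We assume that, for $i\leq m$,
\begin{equation}\label{small}
C_{i+1}(0;1,\dots,1)\leq0.01\lambda_i,\qquad C_{i+1}(w_i;w_{i+1},\dots)\leq0.2\lambda_iw_i .
\end{equation}
\end{parrafo}

\begin{theorem}\label{dom}
Given a finite set of homogeneous elements of $A_1$, there are triangular coordinates and weights $\delta\geq0$ such that $\delta\geq u$ on this set and
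\[C_1(\delta)\leq C_1(\mathbf u)+K\Delta/p .\]
If $\Delta=0$, then either $C_1(\delta)<C_1(\mathbf u)$, or else $\delta=\mathbf u$ and $u(y_i)=u_i$ in these coordinates.
\end{theorem}

We need two lemmas. The proof of the theorem is given in \ref{domproof}.

\begin{lemma}\label{crude}
Let $v$ be a valuation of $A_i$ with $v(x_l)=0$. Fix triangular coordinates with $v(y_i)$ maximal, and let $y_l$ run over the coordinates of $A_i$ over $\kappa$, including $z$. Suppose that $Qv(G_\beta)\geq v(G)-(Q-1)a'$ whenever $G$ is homogeneous and all $y_l$ have exponent $Q-1$ in $m_\beta$. Then $E=a'-\sum v(y_l)\geq0$, and the weights
\[\delta_i=v(y_i)+E/2,\qquad \delta_l=v(y_l)+E\quad(l\neq i)\]
satisfy $\delta\geq v$ on homogeneous elements.
\end{lemma}

\begin{proof}
The maximum of $v(y_i)$ exists because homogeneous pieces have finite dimension over $k$. Taking $G=\prod y_l^{Q-1}$ gives $E\geq0$. Let $\alpha\neq0$ be a vertex of the Newton polytope of a homogeneous $G$, so that $y^{N\alpha}$ occurs in $G^N$. If $N\alpha_i<2Q$ and $N\alpha_l<Q$ for $l\neq i$, then
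\[G^N\,y_i^{2Q-1-N\alpha_i}\prod_{l\neq i}y_l^{Q-1-N\alpha_l}\]
has a homogeneous component in which $y_i$ occurs. It is a unit times some $y_i-g$, so its value is at most $v(y_i)$. The hypothesis gives $N(v(G)-v(y^\alpha))\leq(Q-1)E$. Letting $Q$ grow, with $N$ maximal, we get $v(G)-v(y^\alpha)\leq E\max(\alpha_i/2,\max_{l\neq i}\alpha_l)$. Hence $v(G)\leq\delta(y^\alpha)$.
\end{proof}

The second lemma is a valuative form of Hilbert's description of the null forms in two variables.

\begin{lemma}\label{disc}
Let $\mathcal H\subset A_i$ be a finite set of non-zero homogeneous elements. There is a finite set $\mathcal J\subset A_{i+1}$ of homogeneous elements with the following property. If a valuation $\delta'$ of $A_{i+1}$ satisfies $\delta'\geq u$ on $\mathcal J$, then there is a Gauss valuation $\psi$ over $\delta'$, of some radius $\varrho$, centered at $0$ or at a root of an element of $\mathcal H$, with
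\[\psi(H)\geq u(H)+\tfrac12(\varrho-u_i)\deg_{y_i}H\qquad(H\in\mathcal H).\]
\end{lemma}

\begin{proof}
Extend $\delta'$ to an algebraic closure, and think of Gauss valuations as discs. For a disc $\psi$ of radius $\varrho$ put $\Theta_\psi(H)=\psi(H)-\frac12\varrho\deg H$. Its \emph{directions} are its residue classes and its complement.

Let $H=c\prod(y_i-\varphi_l)$ have even degree. To each partition of the roots into pairs attach the element $c\prod(\varphi_l-\varphi_{l'})$, the product being over the pairs. Its value is at least $\Theta_\psi(H)$. Equality holds if paired roots lie in different directions, and such a partition exists if no direction contains more than half of the roots. The elementary symmetric functions of the squares of these elements lie in $A_{i+1}$ and are homogeneous. Their values determine the least value of the attached elements, in a non-decreasing way. So, if $\delta'\geq u$ on these symmetric functions, then
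\begin{equation}\label{half}
\Theta_\psi(H)\geq\Theta_u(H)\quad\text{if no direction of $\psi$ has more than half of the roots.}
\end{equation}
Let $\mathcal J$ consist of these functions for all products $H^{2e}H'^{2e'}$, with $H,H'\in\mathcal H$, and $e,e'$ at most one plus the largest degree in $\mathcal H$.

The discs centered at $0$ or at the roots form a tree with finitely many edges and rays. On it, $\min_{H\in\mathcal H}(\Theta_\psi(H)-\Theta_u(H))$ is piecewise linear. Suppose that it is everywhere negative. Take a disc where it is maximal, and consider the $H$ that attain the minimum there. The slope of $\Theta(H)$ in a direction is the number of roots in that direction minus $\frac12\deg H$. By \eqref{half} for $H^2$, each such $H$ has slope $\sigma_H>0$ in one direction, and hence slope at most $-\sigma_H$ in the others. By maximality, this direction is different for two of them, $H$ and $H'$. Then $H^{4\sigma_{H'}}H'^{4\sigma_H}$ has no positive slope, which contradicts \eqref{half}.
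\end{proof}

\begin{parrafo}\label{domproof}{\bf Proof of Theorem~\ref{dom}.}
Choose coordinates with every $u(y_i)$ maximal. Put $\Delta_{m+1}=\Delta$ and $\Delta_i=\Delta_{i+1}+u_i-u(y_i)$. Then $\Delta_i\geq\Delta_{i+1}\geq0$.

\emph{Claim.} Given a finite homogeneous set $\mathcal S\subset A_i$, there is one $\mathcal J\subset A_{i+1}$ such that, for any monomial $\delta'\geq0$ with $\delta'\geq u$ on $\mathcal J$, there is a monomial $\delta\geq0$ with $\delta\geq u$ on $\mathcal S$ and
\begin{equation}\label{lift}
C_i(t;\delta)\leq C_i(t;u_i,\delta')+\Delta_i/p\quad\text{for all }t.
\end{equation}

We may assume that $\mathcal S$ contains $y_i$ and is closed under Hasse derivatives in $y_i$. For a non-unit $G\in\mathcal S$ put $M_G=w(G)/w_i\geq\deg_{y_i}G$, and choose $N,Q$ with $(p-1)Q\leq NM_G<pQ$. Write $G^N=\sum G_\beta^Qm_\beta$. Each $G_\beta$ has degree less than $p$ in $y_i$. Apply (U2) to $G^N$ times the monomial in $y,z$ that raises their exponents in $m_\beta$ to $Q-1$. This shows that every summand has $u$-value at least $Nu(G)-Q\Delta_i$.

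Apply Lemma~\ref{disc} to all these summands. We get $\mathcal J$, and a disc whose center $\varphi$ has degree less than $p$ over the fraction field $F$ of $A_{i+1}$. If $\varrho\leq u_i$, then
\begin{equation}\label{psi}
\psi(G)\geq u(G)-\xi M_G\quad(G\in\mathcal S),\qquad \xi=\frac{u_i-\varrho}2+\frac{\Delta_i}{p-1}.
\end{equation}
If $\varrho>u_i$, the same holds with $\xi=\Delta_i/(p-1)$. Applied to the derivatives of $G$, it shows that the coefficient of $(y_i-\varphi)^l$ in $G$ has value at least $u(G)-lu_i-\xi M_G$. So we may replace $\varrho$ by $u_i$, and \eqref{psi} holds with $\varrho\leq u_i$ in all cases.

Next we check that Lemma~\ref{crude} applies to $\psi$, with $a'=\varrho+\sum\delta'_l$, in the coordinates of $\delta'$. Indeed $\psi(D_{y_i}^{(Q-1)}G)\geq\psi(G)-(Q-1)\varrho$, and $D_{y_i}^{(Q-1)}G=\sum G_\beta^Qm'_\beta$, where the $m'_\beta$ are the basic monomials of $A_{i+1}$. Their initial forms are a basis of the graded field $\gr F$ over $(\gr F)^Q$. Since $[\gr F(\varphi):\gr F]<p$ is prime to $p$, they remain independent over $(\gr F(\varphi))^Q$. Expanding the $G_\beta$ in powers of $y_i-\varphi$, we see that the value of the sum is the least value of its terms, as required.

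So let $E=\varrho-\psi(y_i-g)$, with $\psi(y_i-g)$ maximal. By Lemma~\ref{crude} and \eqref{psi},
\[\delta=(\varrho-E/2,\ \delta'+E(1,\dots,1))+\xi w/w_i\]
satisfies $\delta\geq u$ on $\mathcal S$. Since $y_i\in\mathcal S$, we have $\delta\geq0$. Put $\gamma=(u_i-\varrho+E)/2$, so that $\delta_i=u_i-\gamma+\Delta_i/(p-1)$. By \eqref{small}, the value of $C_{i+1}$ at $\delta$ exceeds its value at $(u_i,\delta')$ by at most $\lambda_i(0.01E+0.2\xi)$. Hence $C_i$ increases by at most
\[\lambda_i\bigl(-0.79\gamma+0.4\gamma+1.41\Delta_i/(p-1)\bigr)\leq\Delta_i/p .\]
This proves the claim.

Suppose that $\Delta_i>0$ and $\Delta_i\geq4\Delta_{i+1}$ for some $i\leq m$, and take the least such $i$. Lemma~\ref{crude} gives $\delta\geq u$ on all homogeneous elements of $A_i$, with $\delta_i\leq u_i-\Delta_i/4$ and the other weights at most $\mathbf u_l+\Delta_i$. So $C_i(t;\delta)\leq C_i(t;\mathbf u)-0.1\lambda_i\Delta_i$. Now use the claim at the levels $i-1,\dots,1$. The gain is inherited at each level, and each error is at most $4^n\Delta_i/p$. Therefore $C_1(\delta)<C_1(\mathbf u)$.

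If there is no such $i$, then $\Delta_i\leq4^n\Delta$ for all $i$. Starting from $\delta^0$, the claim gives the required inequality. If moreover $\Delta=0$, then $\Delta_1=0$, and $\delta=\mathbf u$ works by Lemma~\ref{crude} (by (U3) if $m=0$). \qed
\end{parrafo}

\part{Approximation of a valuation}\label{p2}

\section{States and steps}

Throughout this part the boundary $x=(x_1,\dots,x_r)$, with $r\geq1$, has rationally independent values, which generate a group $\Lambda$. We fix generators of a non-zero ideal $I\subset R$ and regard them in all later rings, without dividing them. Set $b^+=(1+\eta)b$. We apply the transformations of Lemma~\ref{perron} without mention whenever a Laurent monomial of non-negative value has to be regular. Permissibility is postponed to Section~\ref{s:perm}.

\begin{parrafo}{\bf Charts.}
A \emph{chart} consists of elements $y_1,\dots,y_d$ of the fraction field, quotients $\hat y_i=y_i/x^{m_i}$ which complete $x$ to a regular system of parameters, and \emph{radii} $a_i\in\Q\Lambda$ with $0\leq a_i<\nu(\hat y_i)$. Let $v$ be the monomial valuation with $v(x_l)=\nu(x_l)$ and $v(\hat y_i)=a_i$, so that $v\leq\nu$ on the ring. Let $\bar I\subset\kappa[[y]]$ be the set of $v$-initial forms of the generators of least value, and let $\ord\bar I$ be their least order in $y$. These forms are homogeneous for the real grading given by $v$.

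We will let the radii increase. The amount of such an increase is the \emph{travel} of the variable. We say that $y_i$ \emph{exits} when $a_i$ reaches $\nu(\hat y_i)\in\Q\Lambda$. Let $e\geq1$ be minimal with $e\,\nu(y_i)=\nu(x^m)\in\Lambda$, and let $c\in k^*$ be the residue of $y_i^e/x^m$.
\begin{enumerate}
\item[i)] If $e=1$, replace $y_i$ by $y_i-cx^m$.
\item[ii)] If $e>1$ the exit is \emph{ramified}. Add $\hat y_i$ to the boundary and apply Lemma~\ref{perron}; this is a Puiseux package in the sense of \cite{CRS}. The new boundary consists of monomials in $x,y_i$, and $\Lambda$ becomes $\Lambda+\mathbb Z\nu(y_i)$. Replace $y_i$ by $y_i^e/x^m-c$, with radius $0$. The other $y_l$ are kept, and the $\hat y_l$ change by units. If $r=1$ we normalize the new $x$ as $x^\alpha y_i^{\alpha'}$ with $0\leq\alpha'<e$.
\end{enumerate}
In both cases $v$ is unchanged. Simultaneous exits are treated in decreasing order of the index.

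The process \emph{stops} as soon as $\ord\bar I<(1+\chi)b^+$, or some $a_i$ reaches a value $\nu(\hat y_i)\notin\Q\Lambda$. Until then, a variable with such a value is treated as one that never exits.
\end{parrafo}

\begin{parrafo}\label{states}{\bf States and their potential.}
In a \emph{state of depth $j$} the variables $y_{j+1},\dots,y_d$ of a chart form the \emph{block}. Each of them has a rational \emph{rate} $\omega_l\in[1,1+\eta]$, equal to $1$ unless otherwise stated. A vector $w=(w_1,\dots,w_{j+1})$ gives weight $w_i$ to $y_i$ for $i\leq j$, and weight $\omega_lw_{j+1}$ to $y_l$ in the block. The state includes rational numbers $\beta_i$ and $\varepsilon_i$ as in \ref{costs}, with $0<\varepsilon_i\leq1$ for $2\leq i\leq j+1$, and a rational $\mu\in[0.85\lambda_{j+1},\lambda_{j+1}]$. We call $\varepsilon_{j+1}$ the \emph{floor}.

Define $C_1$ by \eqref{cost} with $C_{j+1}=\mu w_{j+1}$. If the block is empty, omit $w_{j+1}$ and take $C_{j+1}=0$. Note that $C_i(1;1,\dots,1)\leq2\lambda_i$. The \emph{closure} $\bar w$ is given by $\bar w_i=\max(w_i,\varepsilon_i\bar w_{i-1})$, and the \emph{cost} is $C(w)=C_1(\bar w)$.

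We call $w$ \emph{admissible} if $0<w_i\leq1$, $w_1\geq\zeta\max w_i$, and $w(\bar I)\geq b^+$ in some coordinates $y_i-g_i$ ($i\leq j$). Here $g_i\in\kappa[y_{i+1},\dots,y_d]$ has no constant term and has the same real degree as $y_i$. The vector $(1,\dots,1)/(1+\chi)$ is admissible. The \emph{potential} $\Phi$ is the infimum of the costs of admissible vectors.

We start at depth $0$, with all radii $0$ and $\mu=0.85\lambda_1$. There $\Phi=\mu b^+/\ord\bar I>0$, and the potential will never decrease. So, for a given cost, the entries of closed admissible vectors are bounded below, and only finitely many monomials can have weight less than $b^+$. Thus these vectors form a finite union of rational polytopes, taken from a fixed finite list. By \emph{the minimizer} we mean the lexicographically least closed admissible vector of cost $\Phi$. For a given cost and given rates, it ranges over a finite set.
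\end{parrafo}

\begin{parrafo}\label{div}{\bf Divisions.}
The \emph{mesh} $h$ is $\nu(x_1)$ if $r=1$. If $r\geq2$ it is a positive element of $\Lambda$, at first $\nu(x_1)$. In that case we may decrease it at will, and we at least halve it at each ramified exit, as happens automatically for $r=1$.

A \emph{division} replaces some of the $\hat y_i$ by their quotients by one monomial $x^m$ with $\nu(x^m)\leq a_i$, and lowers their radii by its \emph{size} $\nu(x^m)$. It is a sequence of blow ups at ideals generated by those $\hat y_i$ and one $x_l$. It changes neither $v$ nor the $y_i$.

Each variable has a \emph{bound} $q_i$, which never increases. In the block the bound is $4h$, with one exception described in the proof of Proposition~\ref{induction}. Outside the block it is constant. Whenever $\max_i(a_i-q_i/2)\geq h$, we make a division of size $h$ of all the variables with $a_i\geq q_i/2$. In this way $a_i\leq q_i$.

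For $l\leq j$ we will also have constants $c_l>0$ with
\begin{equation}\label{reserve}
c_l\leq\min(a_l,q_l/4),\qquad q_{l+1}\leq\varepsilon_{l+1}c_l ,
\end{equation}
where $q_{j+1}$ is the largest bound in the block. The divisions just described preserve these inequalities. We do not require $c_j$ if the block is empty, or if the floor is $1$ and $q_{j+1}\leq q_j$.
\end{parrafo}

\begin{parrafo}\label{steps}{\bf Steps.}
Let $w$ be the minimizer. In the corresponding changes of coordinates, made for $i=j,\dots,1$, we may drop from $g_i$ all terms of weight at least $w_i$. For each remaining term $x^m\hat y^\gamma$ in the change of $\hat y_i$, \eqref{reserve} and $w=\bar w$ give
\begin{equation}\label{regular}
\textstyle\sum_l\gamma_lq_l\leq c_i\,w(\hat y^\gamma)/w_i\leq c_i .
\end{equation}
(In the cases where $c_j$ is not required, $g_j=0$.) Hence $\nu(x^m)=a_i-\sum\gamma_la_l\geq0$. So this is a change of regular parameters, and we make it.

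We call a level $i\leq j$ \emph{good} if $0.2\lambda_iw_i\geq C_{i+1}+\lambda_i\varepsilon_iw_{i-1}$ at $w$. Now let each radius increase at a speed equal to its weight. Then $v(I)$ increases at speed $b^+$. This goes on until a variable exits, or a new monomial of a generator reaches the least value. This is a \emph{step}. We may also end it earlier, at any time in $\Q\Lambda$, and then we call it \emph{short}. The total time of all steps is at most $\nu(I)/b^+$.

There is an \emph{event at level $i\leq j$} in two cases:
\begin{enumerate}
\item[(E1)] $i$ is the least level which is not good. In this case we make a short step.
\item[(E2)] All levels are good, and $i$ is the least index with a ramified exit.
\end{enumerate}
After an event, $y_i,\dots,y_j$ join the block, and the depth becomes $i-1$. Their bounds are lowered, and the resulting divisions are made, before the exits are treated.
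\end{parrafo}

\begin{proposition}\label{monotone}
A step does not decrease the potential, if the new state is given the following data.
\begin{enumerate}
\item Without events or ramified exits, the cost is unchanged.
\item Without events, but with a ramified exit in the block, $\mu$ is increased by $K/p$.
\item After an event at level $i$, the rates are $1$, $\mu=0.85\lambda_i$, the floor is $\varepsilon_i$, and $\beta_{i-1}$ is increased by $2\lambda_i\varepsilon_i$ if $i>1$.
\end{enumerate}
In \textup{(1)} and \textup{(2)} the rates may be reset to $1$, and we require this if variables with different rates exit together. Moreover, in these two cases the floor may be lowered if $w_{j+1}>\varepsilon_{j+1}w_j$.
\end{proposition}

\begin{proof}
Let $m$ be the new depth. At the end of the step, before treating the exits, the elements of $\bar I$ are polynomials of $w$-degree at most $b^+$. Their parts of degree $b^+$ are the parts of weight $b^+$ of the old elements of $\bar I$. Homogenize them to weight $b^+$ with a variable $T$ of real degree $0$ and suitable weight. We obtain homogeneous elements $G\in A_1=\kappa[y,T]$, and we take $z=(y_{m+1},\dots,y_d,T)$.

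\emph{The old potential.} As $C_{m+1}(t;\delta)$ in \ref{costs} take the old $C_{m+1}$, evaluated on the closure of $(t,\delta)$. The entry of the old block is $\max\delta_l/\omega_l$, and the weight of $T$ is ignored. In case (E1), replace the maximum in $C_{m+1}$ by its second term. If the floor is to be lowered, omit the closure. The levels $i\leq m$ are good, so \eqref{small} holds and $w_i>\varepsilon_iw_{i-1}$. Hence the resulting function $\hat C$ agrees with $C$ near $w$.

Put $\omega_l=1$ for $l\leq j$. We claim that
\begin{equation}\label{test}
\Phi\leq\hat C(\delta)\quad\text{if $\delta\geq0$, $\delta_l\leq\omega_l$ for $l\leq d$, and all $\delta(G)\geq b^+$.}
\end{equation}
Indeed, setting $T=0$ shows that $(w+t\delta)/(1+t)$ is admissible in the old state for small $t>0$, and $\hat C$ is sublinear. The condition $w_1\geq\zeta\max w_i$ is strict at $w$ if level $1$ is good. Otherwise $m=0$, and we will only use \eqref{test} for vectors $\delta$ that satisfy this condition.

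\emph{The new potential.} Let $(u_1,\dots,u_m,\sigma)$ be closed and admissible in the new state. It defines a valuation of $\kappa[y]$, monomial in the new coordinates, which are regular parameters at a prime. Extend it to a valuation $u$ of $A_1$, so that $u(T)=0$ and $u(H)=u(H|_{T=1})$ for homogeneous $H$. Then (U1) and (U2) hold, $u(G)\geq b^+$, and $\Delta\leq2n\sigma$. We choose $\delta^0$ as follows.

In (1) and (2), a new block coordinate involves only $x$ and old block variables with a common rate. So $D^{(\gamma)}$ lowers $u$ on $A_{m+1}$ by at most $\sigma\sum\gamma_l\omega_l$. Differentiating a polynomial down to a unit, we get
\begin{equation}\label{degree}
u(H)\leq\sigma\deg_\omega(H|_{T=1})\quad\text{for homogeneous } H\in A_{m+1}.
\end{equation}
So $\delta^0=\sigma w/w_{j+1}$ works. (If the block is empty, take $\delta^0=0$.) In (1) we translate the exiting block variables by multiples of powers of $T$, and then $\Delta=0$.

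In case (E1), with $i=m+1$, take $\delta^0=(\sigma,\dots,\sigma)$. In case (E2) take $\delta^0=(\sigma/2,\sigma,\dots,\sigma)$. To check (U3), let $y_i^\alpha z^\gamma$ occur in $H$, with $z^\gamma$ free of $y_i$. Then $D^{(\gamma)}H$ is monic of degree $\alpha$ in $y_i$, up to a unit. Reduce it modulo the center of $u$ on the ring of the later variables. By homogeneity it becomes a power of $y_i$ times a polynomial in $y_i^e$, with $e\geq2$. So its order at the new coordinate is at most $\alpha/2$, and $u(H)\leq\sigma(\alpha/2+|\gamma|)$. In both cases \eqref{cost} gives
\[C_i(t;\delta^0)\leq0.83\lambda_i\sigma+\lambda_i\varepsilon_it\qquad\text{for }\varepsilon_it\leq\sigma .\]

Apply Theorem~\ref{dom} to all Hasse derivatives in $y$ of the $G$. With the data in the statement, we obtain $\delta$ such that $\hat C(\delta)$ is at most the new cost of $(u_1,\dots,u_m,\sigma)$.

\emph{Truncation.} Write $|\gamma|_\omega=\sum\gamma_l\omega_l$. Since $u_i\leq1$ and $\sigma\leq1$, we have $\delta(D^{(\gamma)}G)\geq u(D^{(\gamma)}G)\geq b^+-|\gamma|_\omega$. In the coordinates of $\delta$, the operator $D^{(\gamma)}$ is an $A_1$-linear combination of old operators $D^{(\gamma')}$ with $|\gamma'|_\omega\leq|\gamma|_\omega$. So the bound $\delta(D^{(\gamma)}G)\geq b^+-|\gamma|_\omega$ holds there too. Given a monomial of $G$, let $\gamma$ be its exponent in the variables with $\delta_l>\omega_l$. The bound shows that its weight is still at least $b^+$ when each $\delta_l$ is replaced by $\min(\delta_l,\omega_l)$. Now \eqref{test} concludes the proof.
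\end{proof}

\begin{lemma}\label{finite}
There is no infinite sequence of steps, none of them short, with fixed cost and rates, without events or ramified exits, and, if $r\geq2$, without exits in the block.
\end{lemma}

\begin{proof}
Along such a sequence $\Phi$ is eventually constant. Take the new minimizer as $u$ in the previous proof. We are then in the case of equality of Theorem~\ref{dom}, so $(w+tu)/(1+t)$ is closed and admissible of cost $\Phi$ in the old state. Thus $u\geq w$ lexicographically, and $w$ is eventually constant.

Measure the time $\tau$ from a moment inside one of these steps. Let $v^*$ be the valuation $v$ at that moment, and keep its values on the variables when these are changed. A step ends when a variable exits, or when
\begin{equation}\label{break}
(b^+-w(P))\,\tau=v^*(P)-v^*(I)
\end{equation}
for a monomial $P$ of a generator with $w(P)<b^+$. So the final times of the steps lie in $\frac1N\Lambda$ for a fixed $N$. They are bounded, which settles the case $r=1$.

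Let $r\geq2$. Then every step ends as in \eqref{break}. Otherwise we could omit $T$ in the previous proof, and the equalities $u(y_i)=u_i>0$ in homogeneous coordinates would show that no variable exits. Choose a finitely generated cone $\Sigma\subset\Q\Lambda$, spanned by positive numbers, which contains $v^*(P)-v^*(I)$ for all monomials $P$ of the generators at $\tau=0$. This is possible by Dickson's lemma. By \eqref{break}, the next final time $\tau$ lies in $\Sigma$. The terms $P'$ then added to $y_i$ satisfy $v^*(P')-v^*(y_i)=(w_i-w(P'))\tau\in\Sigma$, so the property of $\Sigma$ is preserved. Hence all final times lie in $\Sigma\cap\frac1N\Lambda$, and this set has only finitely many elements below any given number.
\end{proof}

\section{The process stops}

Every operation in this section may be interrupted by an event or by the stop. By Lemma~\ref{finite}, each of them takes finitely many steps. The block is \emph{synchronized} if its radii are congruent modulo $\Lambda$. This property is preserved when the rates are equal. To \emph{refine} means, if $r=1$, to make steps up to the next ramified exit in the block. If $r\geq2$, it means to replace $h$ by a mesh which is at most $h/2$.

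\begin{lemma}\label{sync}
The block can be synchronized with a travel of at most $Kh/\eta$, without decreasing the potential, at the price of increasing $\mu$ by $K(\log p)/p$.
\end{lemma}

\begin{proof}
First we show that passing from rates $1$ to other rates costs $K/p$ in $\mu$. Let $w$ be admissible for the new rates. Multiply $w_{j+1}$ by $1+\eta$, and raise $w_1$ to $\zeta(1+\eta)w_{j+1}$ if it is smaller. If the last entry now exceeds $1$, take a convex combination with $(1,\dots,1)/(1+\chi)$, giving the latter the coefficient $4\eta/\chi$. The result is admissible for the rates $1$, and its cost exceeds that of $w$ by at most $Kw_{j+1}/p$.

It suffices to merge two congruence classes. If $r\geq2$, give rate $1$ to one class and rate $1+\eta$ to the others. Since $\Lambda$ is dense, an arbitrarily small travel does it.

Let $r=1$. The evolution of $x$ and of the block variables depends only on the order of their exits, so we can plan it in advance. Imagine that they move at equal rates. Let $t$ be the first travel at which some radius lies in $\Lambda$ and the mesh is at most $\eta t$. Two exits of the same variable are at least the later mesh apart. Hence $t$ exists, $t\leq h/\eta+h$, and at most $K\log p$ ramified exits occur up to $t$. Let $\Lambda'$ be the group at that moment, and let $\Omega$ be the set of block variables with radius in $\Lambda'$.

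If $\Omega$ contains two of the original classes, we use equal rates. Otherwise let $t'\leq\eta t$ be the least further travel after which a variable outside $\Omega$ exits or has radius in $\Lambda'$. Give rate $1$ to $\Omega$ and rate $1+t'/t$ to the other variables. Their exits are advanced by less than $t'$, while each of them came at least $t'$ after every earlier exit in $\Omega$. So the order of the exits is unchanged, and different rates do not exit together before the end. When $\Omega$ has travelled $t$, another class has joined it.
\end{proof}

\begin{lemma}[Splitting]\label{split}
Consider a state of depth $j<d$, with synchronized block and $\mu\leq0.96\lambda_{j+1}$. Make a short step and, by divisions, make the radii in the block equal. After a suitable $k$-linear change of the $\hat y_l$ in the block, we can pass to depth $j+1$ without decreasing the potential. Here $\beta_{j+1}=0$, $\varepsilon_{j+1}$ is the old floor, and the new block has $\mu=0.85\lambda_{j+2}$ and floor $1$.
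\end{lemma}

\begin{proof}
Let $\Phi$ be the potential before the step. Suppose that for every linear change there is a closed admissible vector $(u_1,\dots,u_{j+1},\sigma)$ of new cost less than $\Phi$; take $\sigma=0$ if the new block is empty. Increasing it, we may assume that its cost is at least $\Phi/2$. As in \ref{states}, finitely many vectors and changes of bounded degree then suffice, so the condition is constructible. Therefore it also holds for a generic linear change, defined over an algebraically closed extension $k'$ of $k$.

Let $u$ be the corresponding valuation, restricted to $\kappa[y]$. After a short step the elements of $\bar I$ are homogeneous, so we can repeat the proof of Proposition~\ref{monotone} with $m=j$ and without $T$. Conditions (U1) and (U2) hold, since components commute with the extension to $k'$. A homogeneous form of degree $\alpha$ in the old block contains $y_{j+1}^\alpha$ after the generic change. So (U3) holds with $\delta^0=(u_{j+1},\dots,u_{j+1})$, and $\Delta\leq u_{j+1}+n\sigma$. We get
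\[\Phi\leq C(u_1,\dots,u_{j+1})+K(u_{j+1}+\sigma)/p\]
for the old cost $C$. The new $C_{j+1}$ is at least $\lambda_{j+1}u_{j+1}+0.85\lambda_{j+2}\sigma$. So the right hand side is at most the new cost, a contradiction.
\end{proof}

\begin{proposition}\label{induction}
From a state of depth $j\geq1$ produced by splitting, one reaches the stop or an event at a level $\leq j$. From the initial state one reaches the stop.
\end{proposition}

\begin{proof}
We use descending induction on $j$. The numbers $\beta_i$ with $i<j$ will not change before the event. For $j=d$ apply Lemma~\ref{finite}. Let $1\leq j<d$, put $\lambda=\lambda_{j+1}$, and suppose that neither outcome ever occurs in the following procedure.

\emph{Choice of $c_j$.} If $r\geq2$, then $a_j>0$. Take $c_j=\min(a_j,q_j/4)$, and refine so that $h\leq c_j/400$. If $r=1$, refine twice. The block has then travelled at least the current mesh $h'$. Since level $j$ is good, $w_j\geq0.004\,w_{j+1}$, so we may take $c_j=0.004\,h'$. After seventeen more refinements, $h\leq c_j/400$.

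\emph{Phases.} Phase number $e=1,2,\dots$ begins just after a refinement, with synchronized block and $\mu\leq0.9\lambda$. It has four parts.

(a) If $r=1$, the radii in the block lie in $\Lambda$, and we make them zero by divisions. Let $\rho$ be the minimum of $h$ and the travel up to the next exit in the block, and lower the bounds in the block to $4\rho$. This is the exception mentioned in \ref{div}. These variables move together, even if an event intervenes, and their radii stay at most $\rho$ until $h\leq\rho$. From then on their bound is again $4h$.

If $r\geq2$, choose $\rho\leq h$ in $\Q c_j$, positive and less than the travel up to the next exit in the block. Then decrease $h$ below $\rho$.

In both cases put $\epsilon_e=4\rho/c_j\leq1/100$. Set $\mu=0.9\lambda$, and lower the floor from its present value $\varepsilon$ to $\epsilon_e$. Then \eqref{reserve} holds. Since $\max(w_{j+1},\varepsilon w_j)\leq w_{j+1}+\varepsilon w_j$, the potential does not decrease if we \emph{pay} by adding $2\lambda\varepsilon$ to $\beta_j$. Let $C^e$, $\Phi^e$ and $w^e$ be the cost, the potential and the minimizer of the resulting state.

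(b) Raise $\mu$ to $0.95\lambda$ and the floor to $100\epsilon_e$, and subtract $5\lambda\epsilon_e$ from $\beta_j$. The potential does not decrease, because
\[0.95\max(w_{j+1},100\epsilon_ew_j)\geq0.9\max(w_{j+1},\epsilon_ew_j)+5\epsilon_ew_j .\]

(c) Make steps until the block has travelled $\rho$. If one of them has $w_{j+1}>100\epsilon_ew_j$, we call the phase \emph{successful}. After the first such step we lower the floor to $\epsilon_e$ without paying, by Proposition~\ref{monotone}. Otherwise we lower it at the end, and pay $200\lambda\epsilon_e$. Now $h\leq\rho$.

(d) Split, and apply the inductive hypothesis. We return to depth $j$ through an event at level $j+1$, which adds $2\lambda\epsilon_e$ to $\beta_j$ and gives $\mu=0.85\lambda$. Synchronize and refine.

We have $\epsilon_{e+1}\leq\epsilon_e/2$. So $|\beta_j|\leq2\lambda+209\lambda\sum\epsilon_e\leq0.01\lambda_j$ at all times, as required.

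\emph{Contradiction.} In an unsuccessful phase $y_j$ travels at least $\rho/(100\epsilon_e)=c_j/400$. Since $w_j\leq1$ and the total time is bounded, all late phases are successful. Between parts (a) of a successful phase and of the next one, $\beta_j$ changes by $(-5+2+2)\lambda\epsilon_e<0$. Hence $C^{e'}(w^e)<C^e(w^e)$ for large $e<e'$.

Let $\mathfrak a_e$ be the ideal generated by the monomials in $y$ that occur in $\bar I$, in the coordinates of $w^e$. There is no infinite antichain of monomial ideals \cite{Ma}, and no infinite strictly ascending chain. So there are large $e<e'$ with $\mathfrak a_e\supset\mathfrak a_{e'}$. Then $w^e$ is admissible in phase $e'$, and
\[\Phi^{e'}\leq C^{e'}(w^e)<C^e(w^e)=\Phi^e .\]
This is impossible, as the potential never decreases.

\emph{Depth $0$.} Refine, and perform the same phases, ignoring $c_j$, $\beta_j$ and the floor. Now $\Phi=\mu b^+/\ord\bar I$, so part (b) multiplies $\Phi$ by $19/18$. Since $\Phi\leq\lambda_1$, there are finitely many phases.
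\end{proof}

\part{Simplification of the multiplicity}\label{p3}

\section{Permissibility of the process}\label{s:perm}

\begin{parrafo}{\bf Proof of Proposition~\ref{key}.}
By Lemma~\ref{perron}, losing at most $\nu(\pi)$ from $\nu(M)$, we may assume that the boundary $x$ has independent values and that $\pi$ divides $M$. We argue by induction on the number $d$ of remaining parameters. Write $J=M^bI$ and let $h_0=\nu(\pi)$, which bounds the mesh. Apply the process of Part~\ref{p2} to $I$.

Let $\ell$ be the integral over time of the largest weight of a variable. Weights are at most $1+\eta$, so $v(I)\geq b\ell$ up to the stop. For $0\leq t\leq1$ let $v_t$ be the monomial valuation with radii $\max(a_i-tq_i,0)$. Thus $v_1$ has all radii zero, and it measures divisibility by monomials in the boundary.

\emph{First estimate.} Put $c=8h_0/\zeta$. We claim that, up to the stop,
\begin{equation}\label{lag}
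v_t(I)\geq b(\ell-tc)\qquad(0\leq t\leq1).
\end{equation}
This holds at the beginning. Divisions, exits and the lowering of bounds do not decrease $v_t$. The linear changes of Lemma~\ref{split} preserve it, since the radii and the bounds involved are equal. The changes in \ref{steps} preserve it by \eqref{regular}.

Consider a step in which $\ell$ grows by $\ell'$. By \eqref{reserve} and $w_1\geq\zeta\max w_i$, each $y_i$ travels at least $q_i\ell'/c$. If $t\geq\ell'/c$, the new $v_t$ is at least the old $v_{t-\ell'/c}$. If $t<\ell'/c$, it is at least the valuation $v$ of the moment when $\ell$ was smaller by $tc$. This proves \eqref{lag}.

\emph{Second estimate.} Let $W$ be the value of the product of $\pi$ and all exceptional equations since the beginning. At first $W=h_0$. The blow ups of Lemma~\ref{perron} leave $W$ unchanged. A division adds its size to $W$. A ramified exit adds $\nu(\hat y_i)\leq4h$, when $\hat y_i$ enters the boundary.

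Each division prescribed in \ref{div} lowers $\max(0,\max_i(a_i-q_i/2))$ by its size. This quantity only grows with $\ell$, or when bounds are lowered. Since bounds never increase, the total size of these divisions is at most $\ell+Kh_0$. The remaining divisions are those of part (a) and of the splitting, and they add at most $Kh$ in each phase. Each phase follows its own refinement, and each ramified exit halves the mesh. Summing geometric series, we get
\[W\leq\ell+Kh_0 .\]

\emph{Permissibility.} Suppose inductively that the transform of $J$ lies in $\pi^b$. Then Lemma~\ref{perron} applies freely. By the two estimates, it allows us to assume that the transform lies in $(N\pi)^b$, with
\begin{equation}\label{stock}
\nu(N)=\nu(M)+v_1(I)/b-W\geq\nu(M)-Kh_0 .
\end{equation}
Take $L$ so large that this exceeds $10h_0$. Before a division by $x^m$, make the exponents of $N/x^m$ non-negative. Then its centers are permissible, and the new transform lies in $\pi^b$. At a ramified exit, Lemma~\ref{perron} applies to $N/\hat y_i$, whose value is at least $\nu(\pi\hat y_i)$. So the whole process is permissible.

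\emph{The stop.} Suppose that a radius has reached $\nu(\hat y_i)\notin\Q\Lambda$. Add $\hat y_i$ to the boundary. Then $d$ drops, $\nu(\pi)\leq5h_0$, and we conclude by \eqref{stock} and induction, for $L$ large.

Otherwise $\ord\bar I<(1+\chi)(1+\eta)b$. Put all the variables in the block, and move them with weights equal to their rates, according to the plan in the proof of Lemma~\ref{sync}. Then move them at equal rates until the radii lie in $\Lambda$. By the argument for \eqref{degree}, the $\omega$-weighted order of $\bar I$ does not increase in any step. So $\ord\bar I$ is multiplied by at most $(1+\eta)^n$, and it ends below $(1+2\chi)b$. Finally make the radii zero by divisions.

In this last stage $v_1(I)$ does not decrease and $W$ grows by at most $Kh_0/\eta$, so it is permissible for $L$ large. After one more application of Lemma~\ref{perron}, $I$ is a monomial times an ideal whose restriction to $x=0$ has order $\ord\bar I$. Hence the residual order is at most $1+2\chi$. \qed
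\end{parrafo}

\section{Proofs of the main results}

Once the residual order is close to $1$, we can follow the induction of characteristic zero, for which see \cite{EV}. We only have to keep the degrees below $p$.

\begin{parrafo}{\bf Marked families.}
A \emph{marked family} $\B$ on $R$ is a non-empty finite set of symbols $(x^\gamma f,\beta)$. Here $f\neq0$, $x^\gamma$ is a monomial in the boundary with rational exponents $\geq0$, and the \emph{mark} $\beta>0$ is rational. Its order is $\min(|\gamma|+\ord f)/\beta$. We identify it with the pair $(J,b)$ generated by the $(x^\gamma f)^{b/\beta}$, for $b$ sufficiently divisible. Transforms are again marked families with the same marks. A family is \emph{resolved} if its order at the center of $\nu$ is less than $1$. Set
\[B_m=(p-1)(1+2\chi)^{n-m}<p\qquad(0\leq m\leq n).\]
\end{parrafo}

\begin{parrafo}{\bf Proof of Theorem~\ref{thm:rees}.}
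We show, by induction on $m=\dim R$, that every family with marks at most $B_m$ can be resolved. The case $m=0$ is trivial, and $m=n$ gives the theorem.

\emph{Restriction.} Let $\mathcal H$ have marks at most $B_{m-1}$, and let $z$ be a parameter having normal crossings with the boundary. Then $\mathcal H\cup\{(z,1)\}$ can be resolved. To see this, write $R$ as the ring of algebraic power series in $z$ over a subring $S$ which contains the other boundary elements. Each symbol $(x^\gamma z^{\alpha}\sum f_lz^l,\beta)$ gives the symbols $(x^\gamma f_l,\beta-\alpha-l)$ on $S$, for $f_l\neq0$ and $\alpha+l<\beta$. If there are none, blow up $z=0$. Otherwise resolve this family along $\nu|_S$, and add $z$ to the ideals of the centers. The construction commutes with these blow ups as long as the center of $\nu$ stays on the strict transform of $z=0$, and when it leaves we are done.

Now write $\B=M\B'$, with $M$ the largest monomial factor, and let $\varrho=\ord\B'$ be the residual order. It lies in $\frac1b\mathbb Z$ for all transforms.

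\emph{Case $\varrho>1+2\chi$.} After blowing up the closed point we have $M\neq1$. Fix this factorization $M\B'$. Centers permissible for $\B'$ are permissible for $\B$, and they preserve the factorization, with $M$ pulled back. A \emph{round} consists of resolving $\B'\cup\{(z,1)\}$, in turn, for each boundary element $z$ present at its beginning, if its strict transform still passes through the center of $\nu$. If $\B'$ gets resolved, the residual order of $\B$ is less than $1$.

Otherwise, at the end of a round all boundary elements come from exceptional divisors of that round. So $\nu(\pi)$ is at most the drop of $\nu(\B')=\min\nu(x^\gamma f)/\beta$ during the round. These drops tend to zero, whereas $\nu(M)>0$ is constant. Thus Proposition~\ref{key} applies after finitely many rounds, and we reach $\varrho\leq1+2\chi$.

\emph{Case $0<\varrho\leq1+2\chi$.} Let $\mathcal C$ be $\B'$ with its marks multiplied by $\varrho$. They are at most $B_{m-1}$. Some symbol $(x^\gamma f,\beta)$ of $\mathcal C$ has $|\gamma|+\ord f=\beta$. If some $\gamma_l>0$, put $z=x_l$. Otherwise $\ord f=\beta<p$, and some derivative $z$ of $f$ of order $\beta-1$ is a parameter. Along sequences permissible for $\B\cup\mathcal C$, the transform of $\mathcal C$ has order at most $1$, and this order times $\varrho$ is the residual order of $\B$. While it equals $1$, the center of $\nu$ stays on the strict transform of $z=0$ (Giraud's lemma, see \cite{EV}).

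Call the present boundary elements \emph{old}, and let $x_1,\dots,x_t$ be those through the center of $\nu$. Consider
\[\mathcal H=\B\cup\mathcal C\cup\{(x_1,1),\dots,(x_t,1)\}.\]
Its centers lie in all the $x_l=0$. So we may remove the old elements from the monomials, subtracting their exponents from the marks and discarding symbols with non-positive marks. Apply the restriction to $\mathcal H$ and $z$, keeping only the new elements in the boundary. The centers also have normal crossings with the full boundary, as they lie in all its old components. At the end $\B$ is resolved, or $\varrho$ drops, or $t$ drops. Repeating this, we resolve $\B$ or reach $\varrho=0$.

\emph{Case $\varrho=0$.} Here $J=M^b$. Blow up the ideal of a minimal set of boundary elements whose exponents in $M$ add up to at least $1$. The order drops each time, so $\B$ gets resolved. \qed
\end{parrafo}

\begin{parrafo}{\bf Proof of Theorem~\ref{thm:mult}.}
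We use the local presentation of the multiplicity (\cite[\S7]{V}, see also \cite[\S5]{ABV}). An \'etale neighborhood of the center of $\nu$ has the form $\Spec S[\theta_1,\dots,\theta_e]$, finite of generic rank $s$ over a smooth $n$-dimensional algebra $S$. The minimal polynomials $f_i(Z_i)$ of the $\theta_i$ have coefficients in $S$ and degrees $d_i\leq s$. The Rees algebra generated by the $f_i$ in degrees $d_i$ has singular locus $F_s(X)$, and this equality is preserved by permissible blow ups.

As $d_i<p$, after translating the $Z_i$ we may write
\[f_i=Z_i^{d_i}+b_{i,2}Z_i^{d_i-2}+\dots+b_{i,d_i}.\]
Let $\G$ be the Rees algebra on $S$ generated by the $b_{i,l}$ in degrees $l$. Then $F_s(X)$ is the copy of $\Sing\G$ inside $Z_1=\dots=Z_e=0$. In particular $\G\neq0$, since $X$ is generically regular.

A $\G$-permissible center thus gives an $F_s$-permissible center. After blowing it up, all points of multiplicity $s$ lie in the charts coming from $S$. There the transforms of the $f_i$ have the same form, and their coefficients generate the transform of $\G$. Apply Theorem~\ref{thm:rees} to $\G$ and the restriction of $\nu$ to $S$. At the latest at the end of the resulting sequence, the center of $\nu$ has multiplicity less than $s$.

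The presentation exists for all reduced equidimensional schemes of finite type over $k$. So we can repeat the argument until the multiplicity is $1$. \qed
\end{parrafo}

\end{document}
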